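# Uniformly sticky Kakeya sets and projections of fractal distributions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Minkowski and packing dimension forms of the Kakeya conjecture, in every dimension, for uniformly sticky Kakeya sets. These are the sets in which, at each scale, the direction of a line determines the line up to boundedly many choices. The proof is by magnification in the space of lines. It rests on a formula for the dimension of every linear image of an ergodic fractal distribution in terms of a countable family of subspaces. The same formula gives the sharp bound for the exceptional set in the projection theorem for Assouad dimension, in all dimensions and codimensions.

## 1. Introduction

The Kakeya conjecture asserts that a compact subset of Euclidean space containing a unit segment in every direction has full dimension. It was proved in the plane by Davies [3] and in $\mathbb R^3$ by Wang and Zahl [19]. A central part is played by *sticky* sets, in which lines with nearby directions stay near each other. They appear in the work of Katz, Łaba and Tao [11], and the three-dimensional theorem is proved by reduction to the sticky case, which was settled in [18]. For sticky sets in $\mathbb R^4$ see Rai Choudhuri [16]. In high dimensions the general bounds of Katz and Tao [12] give about $0.6$ times the ambient dimension.

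This paper treats, in all dimensions, the case in which stickiness holds with a constant independent of the scale. We know of no earlier argument giving full dimension for this class in high dimensions.

Our starting point is the method of Hochman [6], which builds on Furstenberg [5] and Hochman–Shmerkin [8]. One replaces an arbitrary measure by a limiting distribution of its magnifications, and bounds its projections below by those of the limit. We apply this to a measure on the space of lines, whose projections are the slices of the Kakeya set. The known semicontinuity of projected dimension controls only slices near infinity. To reach slices in a prescribed bounded region we prove a structure theorem for the projections of the limit.

The rest of this introduction states the results. The proofs occupy Sections 2–6, and Section 7 contains examples.

### 1.1. Standing notation

Logarithms are in base 2, and $\lambda$ is Lebesgue measure. Let $\mathcal D_n$ be the partition of Euclidean space into half-open dyadic cubes of side $2^{-n}$, and $N_n(E)$ the number of these cubes meeting $E$. We write $H(\mu,\mathcal A)$ and $H(\mu,\mathcal A|\mathcal B)$ for Shannon entropy and conditional entropy. For a subspace $W\le\mathbb R^d$, let $\pi_W$ be the orthogonal projection with *kernel* $W$.

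A point $w=(a,v)\in\mathbb R^m\times\mathbb R^m$ represents the line $\{(a+tv,t):t\in\mathbb R\}$ in $\mathbb R^{m+1}$. Its position at time $t$ and its direction are
$$\pi_t(w)=a+tv,\qquad \pi_\infty(w)=v .$$

### 1.2. Sticky Kakeya sets

**Definition 1.1.** A bounded set $L\subseteq\mathbb R^{2m}$ is *$C$-sticky* if, for every $n\ge0$ and every $I\in\mathcal D_n(\mathbb R^m)$,
$$N_n(L\cap\pi_\infty^{-1}I)\le C .$$
It is *uniformly sticky* if it is $C$-sticky for some $C$.

For example, the graph of a function $v\mapsto a(v)$ on $[0,1)^m$ is uniformly sticky if, for each $n$, the first $n$ binary digits of $a(v)$ depend only on the first $n$ digits of $v$. The dependence may otherwise be arbitrary. The union of the corresponding lines can have measure zero (Section 7.1).

**Theorem 1.2.** *For every $m,C\ge1$ and $\varepsilon>0$ there is an $n_0$ with the following property. Let $L\subseteq[0,1)^{2m}$ be $C$-sticky, and let $K\subseteq\mathbb R^{m+1}$ be a Borel set such that*
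$$\lambda\{t\in[0,1]:(\pi_tw,t)\in K\}\ge\varepsilon\qquad\text{for all }w\in L .$$
*Then for all $n\ge n_0$,*
$$N_n(K)\ge 2^{(1-\varepsilon)n}\,N_n(\pi_\infty L).$$

**Corollary 1.3.** *Let $L\subseteq \mathbb R^{2m}$ be either uniformly sticky, or a Borel set of $\sigma$-finite $m$-dimensional packing measure. Suppose that $\pi_\infty L$ is not Lebesgue null. Then every bounded set containing a non-degenerate segment of each line in $L$ has lower Minkowski dimension and packing dimension $m+1$.*

See Section 5. This is not the whole sticky Kakeya conjecture of [18]. That conjecture assumes only that $L$ has packing *dimension* $m$, and asks for Hausdorff dimension. We do not prove it, and we obtain Hausdorff dimension only in the setting of Corollary 1.8.

Both results follow from an inequality that holds for every measure on lines. It says that most slices have at least as much entropy as the directions have locally.

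**Theorem 1.4.** *For all integers $m,l\ge1$ and every $\eta>0$ there is an $n_0$ with the following property. For every $n\ge n_0$ and every probability measure $\mu$ on $[0,1)^{2m}$,*
$$H(\pi_t\mu,\mathcal D_n)\ \ge\ \frac1l\sum_{i=0}^{n-1}H(\mu,\pi_\infty^{-1}\mathcal D_{i+l}\,|\,\mathcal D_i)-\eta n$$
*for all $t\in[0,1]$ outside a set of measure at most $\eta$.*

### 1.3. Projections of fractal distributions

Fractal distributions are the scale-invariant distributions on measures that arise by magnifying a measure at typical points [6]. For an ergodic fractal distribution (EFD) $P$ on $\mathbb R^d$ and a linear map $\pi$, let $E_P(\pi)$ be the almost sure dimension of $\pi\mu$ for $\mu\sim P$. Write $D(W)=E_P(\pi_W)$. Then
$$0\le D(W)-D(W')\le\dim W'-\dim W\qquad\text{for }W\le W'.\tag{1}$$

**Definition 1.5.** A subspace $U$ is *critical* if

1. $D(U')>D(U)$ for every $U'\subsetneq U$, and
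2. $D(U'')+\dim U''>D(U)+\dim U$ for every $U''\supsetneq U$.

**Theorem 1.6.** *An EFD $P$ has at most countably many critical subspaces, and for every linear map $\pi$ on $\mathbb R^d$,*
$$E_P(\pi)=\min\{D(U)+\dim\pi U\ :\ U\text{ critical}\}.$$

Thus the dependence on $\pi$ is through the ranks of its restrictions to countably many subspaces. Rank is generically maximal in a polynomial family, so we obtain the following.

**Corollary 1.7.** *If $P$ is an EFD on $\mathbb R^{2m}$, then $E_P(\pi_t)\ge E_P(\pi_\infty)$ for all but countably many $t$.*

See Section 4. Hochman and Shmerkin [8] proved that $E_P$ is lower semicontinuous. For $d=2$, Theorem 1.6 says that there are only countably many exceptional directions. This is a theorem of Wu [20], and it is the closest earlier result. It concerns the full family of planar projections, whereas for $m\geq2$ the maps $\pi_t$ form a curve of high codimension in the Grassmannian.

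Several ingredients have familiar antecedents.

- Obtaining almost invariance from the convergence of monotone entropy increments goes back to Kaimanovich and Vershik [10].
- The resulting invariance along a line resembles graininess in [11] and saturation in Hochman's inverse theorem [7], although we use neither result.
- Critical subspaces, and the formula above, are analogous to the cyclic flats of a matroid and the rank formula they give [2].

### 1.4. Further consequences

A measure is *uniformly scaling* and *generates* $P$ if its magnifications at almost every point equidistribute for $P$.

**Corollary 1.8.** *Let $\mu$ be a uniformly scaling probability measure on $\mathbb R^{2m}$ generating an EFD $P$, and let $L$ be a Borel set with $\mu(L)>0$. Then*
$$\dim_H\{(\pi_tw,t):w\in L,\ 0\le t\le1\}\ge1+E_P(\pi_\infty).$$

For a self-similar measure defined by homotheties with strong separation, the right side is $1+\dim\pi_\infty\mu$ by [6, §7.2].

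**Corollary 1.9.** *Let $\mu$ be a self-similar measure on $\mathbb R^d$ with strong separation. Let $G$ be the identity component of the closed group generated by the orthogonal parts of its similarities. If $G$ acts irreducibly, then $\dim\pi\mu=\min\{\operatorname{rank}\pi,\dim\mu\}$ for every linear $\pi$.*

In [8] the group is required to act minimally on the Grassmannian. See Algom and Shmerkin [1] for a later criterion.

Finally, consider Assouad dimension $\dim_A$. Fraser [4] showed that almost every rank $k$ projection of a set $F$ has Assouad dimension at least $\min\{k,\dim_AF\}$. In the plane, Orponen [14] showed that the exceptional set has dimension zero, and Wu [20] that it is countable. The following theorem gives the sharp bound in general.

**Theorem 1.10.** *Let $F\subseteq\mathbb R^d$, $s=\dim_AF$, $1\le k<d$ and $0<\alpha\le\min\{k,s\}$. The set of $(d-k)$-dimensional subspaces $W$ with $\dim_A\pi_WF<\alpha$ is empty if $s-\alpha\ge d-k$. Otherwise it lies in a countable union of submanifolds of dimension at most*
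$$k(d-k)-(k+1-\lceil\alpha\rceil)(\lfloor s-\alpha\rfloor+1).$$
*This bound is attained for every such $d,k,s,\alpha$.*

See Sections 6 and 7.2.

### 1.5. Open problems

1. Does Corollary 1.3 hold for Hausdorff dimension? Our proof uses compactness and gives no rate of decay for the measure of the exceptional times in Theorem 1.4.
2. Does Theorem 1.2 hold with $C=2^{\eta n}$, for some $\eta=\eta(m,\varepsilon)>0$? Orponen and Ren [15] show that, for planar projections, regularity with such a loss is substantially weaker than regularity with a fixed constant.

## 2. Preliminaries

### 2.1. Entropy

It is convenient to average over translations of the grid, as in [17]. For a compactly supported probability measure $\sigma$ on $\mathbb R^r$ and $n\ge0$, set
$$H_n(\sigma)=\int_{[0,1)^r}H(\sigma,\mathcal D_n+\zeta)\,d\zeta .$$
We use the following standard properties.

**(E1)** $H_n$ is translation invariant, and $H_n(\sigma)=H(\sigma,\mathcal D_n)+O(1)$. If $\sigma'$ is the image of $\sigma$ under $x\mapsto2^{-i}x$, then $H_{n+i}(\sigma')=H_n(\sigma)$. A Lipschitz map increases $H_n$ by at most a constant independent of $n$ and $\sigma$.

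**(E2)** For $n\ge i$, the difference $H_n-H_i$ is an average of conditional entropies. Hence it is concave in $\sigma$, with values in $[0,r(n-i)]$.

**(E3)** $H_n$ is weakly continuous on the measures supported in a fixed compact set. This holds because the cell boundaries are $\sigma$-null for almost every $\zeta$.

For a finite signed measure define the seminorm
$$\|\sigma\|_n=\int_{[0,1)^r}\sum_{I\in\mathcal D_n+\zeta}|\sigma(I)|\,d\zeta .$$
It is invariant under the translations $\tau_h(x)=x+h$, and it satisfies
$$|\sigma(\mathbb R^r)|\le\|\sigma\|_n\le|\sigma|(\mathbb R^r),\qquad\|\delta_x-\delta_y\|_n=O(2^n|x-y|).\tag{2}$$

**Lemma 2.1.** *For fixed $q$, the function $H_n-H_{n-q}$ on probability measures is uniformly continuous with respect to $\|\cdot\|_n$, with a modulus independent of $n\ge q$.*

*Proof.* For each $\zeta$, the conditional entropy is a sum over the coarse cells of $\Psi(p)$. Here $p\in[0,\infty)^{2^{rq}}$ lists the masses of the subcells, and $\Psi(p)=|p|_1H(p/|p|_1)$. The function $\Psi$ is continuous and positively homogeneous of degree one. So for each $\varepsilon>0$ there is an $M$ with
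$$|\Psi(p)-\Psi(p')|\le\varepsilon(|p|_1+|p'|_1)+M|p-p'|_1 .$$
Sum over the coarse cells and integrate over $\zeta$. ∎

### 2.2. CP-distributions

We use the symbolic form of Furstenberg's construction [5], in which magnification has no discontinuities. Let $\Omega=(\{0,1\}^d)^{\mathbb N}$. A sequence $\omega$ codes the point $\sum_i2^{-i}\omega_i\in[0,1]^d$, and $\omega_{\le i}$ denotes its first $i$ digits. For $\mu\in\mathcal P(\Omega)$ and linear $\pi$, we write $\pi\mu$ for the image of $\mu$ under the coding map followed by $\pi$.

For a finite word $u$ with $\mu[u]>0$, let $\mu^u$ be the law of the remaining digits given that $\omega$ begins with $u$. The formula
$$Tf(\mu)=\sum_{u\in\{0,1\}^d}\mu[u]\,f(\mu^u)$$
defines a Markov operator on the continuous functions on the compact space $\mathcal P(\Omega)$. A *CP-distribution* is a $T$-stationary probability distribution $Q$ on $\mathcal P(\Omega)$. Thus if $\mu\sim Q$ and $\omega\sim\mu$, then $\mu^{\omega_{\le i}}\sim Q$ for every $i$.

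The extreme CP-distributions are called *ergodic*. By the standard theory of Markov operators, every CP-distribution is an integral of ergodic ones. For ergodic $Q$ and continuous $f$, the averages $\frac1n\sum_{i<n}T^if$ converge in $L^1(Q)$ to $\int f\,dQ$.

### 2.3. Limits of magnifications

The distribution $\langle\mu\rangle_n$ of the first $n$ magnifications of $\mu$ is defined by
$$\int f\,d\langle\mu\rangle_n=\frac1n\sum_{i=0}^{n-1}T^if(\mu).$$

**Lemma 2.2.** *If $\mu_k\in\mathcal P(\Omega)$ and $n_k\to\infty$, then every accumulation point of $\langle\mu_k\rangle_{n_k}$ is a CP-distribution.*

*Proof.* For continuous $f$, the function $Tf-f$ is continuous, and its integral against $\langle\mu_k\rangle_{n_k}$ is at most $2\|f\|_\infty/n_k$ in absolute value. ∎

## 3. Basic properties of projected dimension

Fix a CP-distribution $Q$.

### 3.1. Monotone approximation

For a linear map $\pi:\mathbb R^d\to\mathbb R^r$ put
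$$\Delta_n(\pi,\mu)=H_{n+1}(\pi\mu)-H_n(\pi\mu),\qquad D_n(\pi)=\int\Delta_n(\pi,\mu)\,dQ(\mu).$$
By (E3), $\Delta_n$ is jointly continuous. Conditioning on the first $i$ digits and using (E1) and (E2) gives
$$\Delta_{n+i}(\pi,\mu)\ge \big(T^i\Delta_n(\pi,\cdot)\big)(\mu).\tag{3}$$
Summing over $i$, we get for $n>p$
$$\frac1nH_n(\pi\mu)\ge\int\Delta_p(\pi,\cdot)\,d\langle\mu\rangle_n-\frac{rp}n .\tag{4}$$

By (3) and stationarity, the continuous functions $D_n$ increase with $n$. Therefore
$$D(\pi):=\lim_nD_n(\pi)=\lim_n\frac1n\int H_n(\pi\mu)\,dQ(\mu)$$
exists and is lower semicontinuous.

By (E1), $D(\pi')\le D(\pi)$ when $\ker\pi\subseteq\ker\pi'$. So $D(\pi)$ depends only on $\ker\pi$, and we write $D(W)=D(\pi_W)$. For $W\le W'$, the level-$n$ cell of $\pi_{W'}w$ determines that of $\pi_Ww$ up to $O(2^{n(\dim W'-\dim W)})$ choices. Hence (1) holds, and Definition 1.5 applies to $Q$.

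**Lemma 3.1.** *Let $Q$ be ergodic, and let $\mathcal K$ be a compact set of linear maps on which $D\ge\beta$. Then*
$$\lim_{n\to\infty}\int\sup_{\pi\in\mathcal K}\Big(\beta-\frac1nH_n(\pi\mu)\Big)_+dQ(\mu)=0 .$$

*Proof.* Let $\varepsilon>0$. The open sets $\{D_p>\beta-\varepsilon\}$ increase with $p$ and cover $\mathcal K$, so one of them contains $\mathcal K$. Fix this $p$. The functions $\Delta_p(\pi,\cdot)$, $\pi\in\mathcal K$, form a compact set in the uniform norm. Applying the ergodic theorem to finite nets in this set shows that
$$\sup_{\pi\in\mathcal K}\Big|\int\Delta_p(\pi,\cdot)\,d\langle\mu\rangle_n-D_p(\pi)\Big|\to0\quad\text{in }L^1(Q).$$
Now use (4) and let $\varepsilon\to0$. ∎

### 3.2. Relation to fractal distributions

Every EFD $P$ is the centering of an ergodic base-2 CP-process [6, Theorem 1.15 and §5]. After passing to binary expansions, the measure marginal $Q$ of this process is an ergodic CP-distribution in our sense. Moreover,
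$$E_P(\pi)=\lim_n\frac1n\int H(\pi\mu,\mathcal D_n)\,dQ(\mu)$$
by [8, Theorems 8.1 and 8.2], as recalled in [6, §6.3]. Thus $E_P=D$.

It therefore suffices to prove Theorem 1.6 and Corollary 1.7 for the function $D$ of an arbitrary ergodic CP-distribution. This is the form in which we prove them, and the form used in Section 5.

### 3.3. Critical subspaces

**Lemma 3.2.** *For every linear $\pi$ and every subspace $U$ we have $D(\pi)\le D(U)+\dim\pi U$. Equality holds for some critical $U$.*

*Proof.* Let $W=\ker\pi$. By (1),
$$D(W)\le D(U+W)+\dim\pi U\le D(U)+\dim\pi U .$$

The function $\Gamma(V)=D(V)+\dim V$ is non-decreasing in $V$. Choose $V\supseteq W$ of maximal dimension with $\Gamma(V)=\Gamma(W)$. Then choose $U\subseteq V$ of minimal dimension with $D(U)=D(V)$. We have
$$D(U)+\dim\pi U\le D(V)+\dim V-\dim W=D(W),$$
so equality holds for $U$. The first condition of Definition 1.5 holds by minimality.

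Suppose the second fails, so that $\Gamma(U'')=\Gamma(U)$ for some $U''\supsetneq U$. Put $e=\dim U''-\dim U$. Then
$$D(U''+V)\le D(U'')=D(V)-e,\qquad \dim(U''+V)\le\dim V+e .$$
Hence $\Gamma(U''+V)\le\Gamma(V)$, and maximality gives $U''\subseteq V$. But then $D(U'')\ge D(V)$, a contradiction. ∎

## 4. Countability of the critical subspaces

Throughout this section $Q$ is ergodic. The main step is the following.

**Proposition 4.1.** *Let $U$ be critical. If $U_k\to U$ in the Grassmannian and $D(U_k)\to D(U)$, then $U_k=U$ for all large $k$.*

*Proof of Theorem 1.6.* By the proposition, $(U,D(U))$ is an isolated point of the graph of $D$ whenever $U$ is critical. A subset of a separable metric space has at most countably many isolated points. The formula is Lemma 3.2. ∎

*Proof of Corollary 1.7.* Fix a subspace $U$. A non-zero minor of $\pi_\infty|_U$ is the leading coefficient of the corresponding minor of $\pi_t|_U$, which is a polynomial in $t$. So $\dim\pi_tU\ge\dim\pi_\infty U$ for all but finitely many $t$. Outside a countable set of $t$ this holds for all critical $U$ at once, and Theorem 1.6 applies. ∎

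### 4.1. Outline of the argument

Suppose two projections at distance $2^{-j}$ have nearly the same dimension. For each of them, the digits of the image near level $j$ are nearly independent of the position along the fiber. The two images differ by a translation of size $2^{-j}$ which depends on that position, so the image must be nearly invariant under differences of these translations. The first condition of Definition 1.5 shows that the differences are not negligible. The second shows that such invariance produces too much entropy.

We now fix notation. Suppose the proposition fails. Passing to a subsequence, assume $U_k\ne U$ for all $k$. In particular $0<\dim U<d$. Let $\pi=\pi_U$. For large $k$ we can write
$$U_k=\ker\pi_k,\qquad\pi_k=\pi+A_k,$$
where $A_k:\mathbb R^d\to U^\perp$ is linear and vanishes on $U^\perp$, with $A_k\neq0$ and $A_k\to0$. Define $j=j_k\to\infty$ by $\frac12<\|2^jA_k\|\le1$. We may assume that $2^jA_k\to B$. Then
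$$U'=U\cap\ker B$$
is a proper subspace of $U$.

Choose $\mu\sim Q$, then $\omega\sim\mu$, and independently a uniform $\zeta\in[0,1)^d$. Let $w$ be the point coded by $\omega$, and put
$$x=\pi w,\qquad z=\pi_kw=x+A_kw .$$
Let $X_n$ and $Z_n$ be the cells of $\mathcal D_n+\zeta$ containing $x$ and $z$. We write $\mathbf H$ and $\mathbf I$ for entropy and mutual information conditioned on $(\mu,\zeta)$. By (E1) and stationarity, for $n\ge i\ge0$,
$$\mathbf H(Z_n\,|\,\omega_{\le i})=\int H_{n-i}(\pi_k\mu)\,dQ(\mu).\tag{5}$$
The same holds with $X$ and $\pi$ in place of $Z$ and $\pi_k$.

### 4.2. Asymptotic independence

**Lemma 4.2.** *There are integers $J=J_k\to\infty$ with $2J\le j$ such that*
$$\mathbf I(X_{j+J};\omega_{\le J}\,|\,X_{j-J})\to0,\qquad\mathbf I(Z_{j+J};\omega_{\le J}\,|\,Z_{j-J})\to0 .$$

*Proof.* First fix $J$ and $p$. By (5) and the monotonicity of $D_n$, once $j-2J\ge p$ we have
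$$\mathbf I(Z_{j+J};\omega_{\le J}|Z_{j-J})=\sum_{n=j-J}^{j+J-1}\big(D_n(\pi_k)-D_{n-J}(\pi_k)\big)\le2J\big(D(U_k)-D_p(\pi_k)\big).$$
By hypothesis and the continuity of $D_p$, the right side tends to $2J(D(\pi)-D_p(\pi))$ as $k\to\infty$. This is arbitrarily small for large $p$. So the information tends to zero for each fixed $J$. The same argument applies to $X$. Now let $J_k\to\infty$ slowly enough. ∎

### 4.3. Almost invariance

Let $\mathcal G$ be the $\sigma$-algebra generated by $(\mu,\zeta,X_{j-J})$, and let $\nu$ be the conditional law of $x$ given $\mathcal G$. Let $w'$ be a conditionally independent copy of $w$ given $\mathcal G$, and set
$$h=A_k(w-w').$$
Then $h\in U^\perp$ and $|h|=O(2^{-j})$.

**Lemma 4.3.** $\mathbb E\|\tau_h\nu-\nu\|_j\to0$ *as* $k\to\infty$.

*Proof.* Fix $(\mu,\zeta)$. Let $R$ range over $\mathcal D_{j-J}+\zeta$ and $u$ over the words of length $J$. Define
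$$\sigma_{R,u}=\int_{[u]}1_{\{x\in R\}}\,\delta_x\,d\mu,\qquad\sigma'_{R,u}=\int_{[u]}1_{\{z\in R\}}\,\delta_z\,d\mu ,$$
and let $p_{R,u}$ and $p'_{R,u}$ be their total masses. Let $\nu_R$ and $\nu'_R$ be the normalizations of $\sum_u\sigma_{R,u}$ and $\sum_u\sigma'_{R,u}$, chosen arbitrarily when the sum is zero. Thus $\nu=\nu_{X_{j-J}}$.

For given $(\mu,\zeta)$, the first information in Lemma 4.2 is the relative entropy of the probability vector $(\sigma_{R,u}(I))$ with respect to $(p_{R,u}\nu_R(I))$, where $I\in\mathcal D_{j+J}+\zeta$. By Pinsker's inequality, the expected $\ell^1$ distance between these vectors tends to zero. By (2), moving all mass to the corners of the cells $I$ costs $O(2^{-J})$ in total. The same reasoning applies to $z$. Therefore
$$\mathbb E\sum_{R,u}\|\sigma_{R,u}-p_{R,u}\nu_R\|_j\to0,\qquad\mathbb E\sum_{R,u}\|\sigma'_{R,u}-p'_{R,u}\nu'_R\|_j\to0.\tag{6}$$

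Let $b_u=A_k\sum_{i\le J}2^{-i}u_i$. On $[u]$ we have $z=x+b_u+O(2^{-j-J})$. Since $|z-x|=O(2^{-j})$ and $\zeta$ is uniform, $\mathbb P(X_{j-J}\ne Z_{j-J})=O(2^{-J})$. Hence, by (2),
$$\mathbb E\sum_{R,u}|p'_{R,u}-p_{R,u}|\le\mathbb E\sum_{R,u}\|\sigma'_{R,u}-\tau_{b_u}\sigma_{R,u}\|_j=O(2^{-J}).\tag{7}$$
Combining (6) and (7) with the translation invariance of $\|\cdot\|_j$, we get
$$\mathbb E\sum_{R,u}p_{R,u}\|\tau_{b_u}\nu_R-\nu'_R\|_j\to0 .$$

Put $\nu'=\nu'_{X_{j-J}}$, which is $\mathcal G$-measurable. Replacing $b_u$ by $A_kw$ costs another $O(2^{-J})$, so $\mathbb E\|\tau_{A_kw}\nu-\nu'\|_j\to0$. The same holds with $w'$ in place of $w$, and the triangle inequality finishes the proof. ∎

### 4.4. The size of the translations

**Lemma 4.4.** *After passing to a subsequence, there is a $c>0$ such that $\mathbb P(|h|\ge c2^{-j})\ge2c$ for all $k$.*

*Proof.* Otherwise $2^jh\to0$ in probability, and hence $B(w-w')\to0$ in probability. Fix $l$. Let $Y$ and $Y'$ be the cells of $\mathcal D_l$ containing $Bw$ and $Bw'$, and write $n=j-J$. With probability tending to one, $Y$ is among the $3^d$ cells equal or adjacent to $Y'$. By conditional independence,
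$$\limsup_{k}\mathbf H(Y|X_n)=\limsup_k\mathbf H(Y|X_n,Y')\le d\log3.\tag{8}$$

For large $k$ we have $n\ge l$, and (5) gives
$$\mathbf H(\omega_{\le l}|X_n)=\mathbf H(\omega_{\le l})+\mathbf H(X_n|\omega_{\le l})-\mathbf H(X_n)\ge\mathbf H(\omega_{\le l})-lD(U).$$
The map $(\pi,B)$ has kernel $U'$, so $\mathbf H(X_l,Y)=lD(U')+o(l)$ as $l\to\infty$. Also $\mathbf H(X_l,Y|\omega_{\le l})=O(1)$. Hence
$$\mathbf H(\omega_{\le l}|X_n,Y)\le\mathbf H(\omega_{\le l}|X_l,Y)=\mathbf H(\omega_{\le l})-lD(U')+o(l),$$
where the error term does not depend on $k$. Subtracting,
$$\mathbf H(Y|X_n)\ge\mathbf I(Y;\omega_{\le l}|X_n)\ge l\big(D(U')-D(U)\big)-o(l).$$
Since $U$ is critical, $D(U')>D(U)$. For large $l$ this contradicts (8). ∎

By Lemmas 4.3 and 4.4 there are $\varepsilon_k\to0$ such that, for large $k$, the event
$$\mathcal E_k=\big\{|h|\ge c2^{-j},\ \|\tau_h\nu-\nu\|_j\le\varepsilon_k\big\}$$
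has probability at least $c$.

### 4.5. Proof of Proposition 4.1

Let $\mathcal V$ be the compact family of subspaces that contain $U$ and have dimension $\dim U+1$. Since $D$ is lower semicontinuous and $U$ is critical,
$$\kappa=\min_{V\in\mathcal V}D(V)+1-D(U)\in(0,1].$$
For an integer $q\geq1$ and $\theta\in\mathcal P(\Omega)$, let $e_q(\theta)$ be the least $e\ge0$ such that
$$\frac1qH_q(\pi\theta)\ge D(U)-e,\qquad1+\frac1qH_q(\pi_V\theta)\ge D(U)+\kappa-e\quad\text{for all }V\in\mathcal V.$$
By Lemma 3.1, $\int e_q\,dQ\to0$ as $q\to\infty$.

Fix $q$, and take $k$ so large that $J>q$. Put $i=j-q$ and $\Phi=H_j-H_i$. Below, implicit constants may depend on $c$ and $d$, but not on $q$ or $k$. The conditional expectation of $\nu$ given $\mu$ is $\pi\mu$, so concavity gives
$$\mathbb E\,\Phi(\nu)\le\int\Phi(\pi\mu)\,dQ(\mu)=\sum_{n=i}^{j-1}D_n(\pi)\le qD(U).\tag{9}$$

We now bound $\Phi(\nu)$ from below. For a word $u$ of length $i$, let $\rho_u$ be the law of $x$ given $\mu$ and $\omega_{\le i}=u$. It is a translate of $\pi\mu^u$ scaled by $2^{-i}$, so
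$$\Phi(\rho_u)\ge q\big(D(U)-e_q(\mu^u)\big)-O(1).\tag{10}$$

On $\mathcal E_k$, let $\gamma$ be the uniform measure on $\{0,h,\dots,(2^q-1)h\}$, and let $V=U+\mathbb Rh\in\mathcal V$. Consider a sum $\xi+\xi'$ of independent points with laws $\rho_u$ and $\gamma$. Its level-$j$ cell determines that of $\pi_V\xi$ up to $O(1)$ choices. Given $\xi$, the sum has $2^q$ equally likely values, of which $O(1)$ lie in any one level-$j$ cell. Thus
$$H_j(\rho_u*\gamma)\ge H_j(\pi_V\rho_u)+q-O(1)=H_q(\pi_V\mu^u)+q-O(1).$$
The support of $\rho_u*\gamma$ has diameter $O(2^{-i})$, so $H_i(\rho_u*\gamma)=O(1)$. Therefore, on $\mathcal E_k$,
$$\Phi(\rho_u*\gamma)\ge q\big(D(U)+\kappa-e_q(\mu^u)\big)-O(1).\tag{11}$$
On $\mathcal E_k$ we also have $\|\nu*\gamma-\nu\|_j\le2^q\varepsilon_k$. So by Lemma 2.1, for large $k$,
$$\Phi(\nu)\ge\Phi(\nu*\gamma)-1.\tag{12}$$

Call $u$ *whole* if the image under $\pi$ of the closed cube coded by $u$ lies in a single cell of $\mathcal D_{j-J}+\zeta$. The word $\omega_{\le i}$ is whole with probability $1-O(2^{q-J})$. If $u$ is whole, then conditioning further on $\mathcal G$ does not change $\rho_u$. Hence
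$$\nu=\sum_{u\text{ whole}}\mathbb P(\omega_{\le i}=u\,|\,\mathcal G)\,\rho_u+\nu'' ,$$
where $\nu''$ is a non-negative measure of expected mass $O(2^{q-J})$.

Recall that $\Phi$ is concave and non-negative. Off $\mathcal E_k$, apply (10) to this decomposition. On $\mathcal E_k$, convolve the decomposition with $\gamma$ and apply (11) and (12). In both cases,
$$\frac{\Phi(\nu)}q\ge D(U)+\kappa1_{\mathcal E_k}-\mathbb E\big(e_q(\mu^{\omega_{\le i}})\,\big|\,\mathcal G\big)-O\big(\nu''(\mathbb R^d)\big)-O(1/q).$$
Take expectations, recall that $\mu^{\omega_{\le i}}\sim Q$, compare with (9), and let $k\to\infty$. This yields
$$c\kappa\le\int e_q\,dQ+O(1/q).$$
The right side tends to zero as $q\to\infty$. This contradiction proves the proposition. ∎

## 5. Kakeya sets

In this section $d=2m$.

**Lemma 5.1.** *For every CP-distribution $Q$, ergodic or not, $D(\pi_t)\ge D(\pi_\infty)$ for Lebesgue almost every $t$.*

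*Proof.* By monotone convergence, $D(\pi)$ is the integral of the corresponding quantities for the ergodic components of $Q$. These are jointly lower semicontinuous in the component and the map, hence jointly measurable. For each component, Corollary 1.7 gives the inequality outside a countable set of $t$. Apply Fubini's theorem. ∎

### 5.1. Proof of Theorem 1.4

Suppose the conclusion fails for measures $\mu_k$ and integers $n_k\to\infty$. Lift $\mu_k$ to $\Omega$ using binary expansions that do not end in an infinite string of ones. By compactness and Lemma 2.2, we may assume that $\langle\mu_k\rangle_{n_k}\to Q$ for a CP-distribution $Q$.

For $\theta\in\mathcal P(\Omega)$, let $f(\theta)$ be the entropy under $\theta$ of the first $l$ digits of the direction $v$. This function is continuous, so
$$\beta_k:=\frac1{ln_k}\sum_{i<n_k}H(\mu_k,\pi_\infty^{-1}\mathcal D_{i+l}|\mathcal D_i)=\frac1l\int f\,d\langle\mu_k\rangle_{n_k}\longrightarrow\frac1l\int f\,dQ .$$
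By the chain rule, and because conditioning reduces entropy,
$$H_{pl}(\pi_\infty\theta)\ge\sum_{i<p}T^{il}f(\theta)-O(1).$$
Integrating against $Q$ and letting $p\to\infty$ gives $\lim\beta_k\le D(\pi_\infty)$.

On the other hand, (4) and (E1) show that for every $t$ and $p$,
$$\liminf_k\frac1{n_k}H(\pi_t\mu_k,\mathcal D_{n_k})\ge D_p(\pi_t).$$
Let $p\to\infty$ and use Lemma 5.1. For almost every $t$, the left side is at least $\lim\beta_k$. Therefore
$$\lambda\Big\{t\in[0,1]:\frac1{n_k}H(\pi_t\mu_k,\mathcal D_{n_k})<\beta_k-\eta\Big\}\to0,$$
contrary to the choice of $\mu_k$. ∎

### 5.2. Proof of Theorem 1.2

We may assume that $\varepsilon\le1$ and $L\neq\emptyset$. Let $\eta=\varepsilon^2/16$, and fix an integer $l\ge1$ with $\log C\le\eta l$. Put $M=N_n(\pi_\infty L)$. Choose one point of $L$ above each level-$n$ cube meeting $\pi_\infty L$, and let $\mu$ be uniform on these $M$ points.

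Write $s_i=H(\pi_\infty\mu,\mathcal D_i)$. This sequence is non-decreasing, with $s_i\le mi$ and $s_n=\log M$. Stickiness gives $H(\mu,\mathcal D_i)\le s_i+\log C$, and so
$$H(\mu,\pi_\infty^{-1}\mathcal D_{i+l}|\mathcal D_i)\ge s_{i+l}-s_i-\log C .$$
Summing over $i<n$ and dividing by $l$ gives at least $\log M-ml-\eta n$. By Theorem 1.4, for $n$ large in terms of $m,C,\varepsilon$,
$$H(\pi_t\mu,\mathcal D_n)\ge\log M-3\eta n\tag{13}$$
for all $t\in[0,1]$ outside a set of measure at most $\eta$.

Let $K_t=\{y:(y,t)\in K\}$ and $p(t)=\pi_t\mu(K_t)$. By hypothesis $\int_0^1p(t)\,dt\ge\varepsilon$. So there is a set of $t$ of measure at least $\varepsilon/4$ on which both $p(t)\ge\varepsilon/2$ and (13) hold. For such $t$, conditioning on whether $\pi_tw\in K_t$ gives
$$H(\pi_t\mu,\mathcal D_n)\le1+p(t)\log N_n(K_t)+(1-p(t))\log M .$$
Together with (13), for $n\ge1/\eta$ this implies
$$\log N_n(K_t)\ge\log M-\frac2\varepsilon(3\eta n+1)\ge\log M-\frac{\varepsilon n}2 .$$
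These times meet at least $(\varepsilon/4)2^n$ dyadic intervals of level $n$. Hence $N_n(K)\ge(\varepsilon/4)2^{(1-\varepsilon/2)n}M$, which proves the theorem for large $n$. ∎

### 5.3. Proof of Corollary 1.3

**Lemma 5.2.** *If $L$ is a Borel set of $\sigma$-finite $m$-dimensional packing measure and $\lambda(\pi_\infty L)>0$, then $L$ has a uniformly sticky subset $L'$ with $\lambda(\pi_\infty L')>0$.*

*Proof.* We may assume that $L$ is bounded and has finite packing measure. By measurable selection, $L$ carries a finite Borel measure $\mu$ with $\pi_\infty\mu=\lambda|_{\pi_\infty L}$.

The density theorem for packing measure [13, Theorem 6.11] says that a set of finite packing measure on which $\liminf_{r\to0}r^{-m}\mu(B_r(w))=0$ is $\mu$-null. So there are $c>0$ and a Borel set $L'\subseteq L$ of positive $\mu$-measure such that
$$\mu(B_r(w))\ge cr^m\qquad\text{for all }w\in L',\ 0<r\le1.$$

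Let $I\in\mathcal D_n(\mathbb R^m)$. Balls of radius $2^{-n}$ centered in $L'\cap\pi_\infty^{-1}I$ lie above the threefold dilate of $I$, so their union has mass at most $3^m2^{-mn}$. At most $3^m/c$ of them can be pairwise disjoint. Thus $L'$ is uniformly sticky, and $\lambda(\pi_\infty L')\ge\mu(L')>0$. ∎

Now let $K$ be a set as in the corollary. Both assertions follow if we show that, whenever $K$ is covered by countably many compact sets $K_i$, one of them has lower Minkowski dimension $m+1$.

For a non-degenerate interval $I$ with rational endpoints, put
$$L_{i,I}=\{w\in L:(\pi_tw,t)\in K_i\text{ for all }t\in I\}.$$
These sets are relatively closed in $L$. They cover $L$, by Baire's theorem applied on each segment. So one of them has a non-null set of directions. It contains a uniformly sticky set $L'$ with a non-null set of directions, either by hypothesis or by Lemma 5.2.

After an affine change of coordinates in $\mathbb R^{m+1}$ we may assume that $I=[0,1]$ and $L'\subseteq[0,1)^{2m}$. This change can be chosen to act on lines by
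$$(a,v)\mapsto(c_1a+c_2v+a_0,\ c_3v+v_0),\qquad c_1,c_3>0,$$
and such a map preserves uniform stickiness. Since $N_n(\pi_\infty L')\ge c'2^{mn}$ for some $c'>0$, Theorem 1.2 shows that $K_i$ has lower Minkowski dimension $m+1$. ∎

## 6. Further applications

We use the following result of Hochman [6, Proposition 1.19 and Theorem 1.23]. If $\mu$ is uniformly scaling and generates an EFD $P$, then $\dim\mu=D(\{0\})$, and the lower Hausdorff dimension of $\pi\mu$ is at least $E_P(\pi)$ for every linear $\pi$.

### 6.1. Uniformly scaling and self-similar measures

*Proof of Corollary 1.8.* The slice at time $t$ is $\pi_tL$, which has positive $\pi_t\mu$-measure. By Corollary 1.7, its Hausdorff dimension is at least $E_P(\pi_\infty)$ for almost every $t\in[0,1]$. The slicing inequality [13, Theorem 7.7] gives the claim. ∎

*Proof of Corollary 1.9.* By [6, §4.3], $\mu$ is uniformly scaling and generates an EFD that is invariant under the orthogonal parts of its similarities. Thus $D(gW)=D(W)$ for $g$ in the group they generate. Lower semicontinuity, applied to $g$ and $g^{-1}$, extends this to the closure of the group.

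Hence $G$ permutes the critical subspaces. Each orbit is connected and countable, so it is a single point. By irreducibility only $\{0\}$ and $\mathbb R^d$ can be critical, and Theorem 1.6 gives $E_P(\pi)\ge\min\{\dim\mu,\operatorname{rank}\pi\}$. The upper bound on $\dim\pi\mu$ is trivial. ∎

### 6.2. Assouad dimension

*Proof of the bound in Theorem 1.10.* By the definition of Assouad dimension, there are $n_p\to\infty$ and sets $F_p\subseteq[0,1)^d$ with
$$N_{n_p}(F_p)\ge2^{(s-1/p)n_p},$$
each $F_p$ being a rescaled intersection of $F$ with a cube. Let $\mu_p$ be uniform on a subset of $F_p$ having one point in each of these level-$n_p$ cubes. Let $Q_0$ be an accumulation point of $\langle\mu_p\rangle_{n_p}$.

Let $g(\theta)$ be the entropy of the first digit under $\theta$. By the chain rule, $\int g\,dQ_0\ge s$. Choose an ergodic component $Q$ of $Q_0$ that is supported in $\operatorname{supp}Q_0$ and has $\int g\,dQ\ge s$. For this component, $D(\{0\})=\int g\,dQ\ge s$.

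Every magnification $\theta$ of $\mu_p$ lies on a rescaled piece of $F$. So for each linear $\pi$ and each $\beta>\dim_A\pi F$,
$$H_n(\pi\theta)\le\beta n+O_{\pi,\beta}(1)\qquad\text{for all }n.$$
By (E3) this bound passes to $\operatorname{supp}Q_0$. Hence $D(W)\le\dim_A\pi_WF$ for every $W$.

Suppose that $\dim W=d-k$ and $\dim_A\pi_WF<\alpha$. By Theorem 1.6 there is a critical $U$ with $D(U)+r<\alpha$, where $r=\dim\pi_WU$. Put $e=\dim(U\cap W)=\dim U-r$. By (1), $D(U)\ge\max\{0,s-\dim U\}$. It follows that
$$r\le\lceil\alpha\rceil-1,\qquad e\ge\lfloor s-\alpha\rfloor+1 .$$
Since $e\le d-k$, this is impossible when $s-\alpha\ge d-k$. In general, for fixed $U$ and $r$, the subspaces $W$ with $\dim\pi_WU=r$ form a submanifold of codimension $(k-r)e$ in the Grassmannian, when there are any. There are only countably many pairs $(U,r)$, and the bound follows. ∎

## 7. Examples

### 7.1. A uniformly sticky set with exceptional times

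Let $L\subseteq\mathbb R^2$ consist of the sums $\sum_{i\ge1}4^{-i}u_i$ with
$$u_i\in\{(1,0),(3,1),(0,2),(2,3)\}.$$
Each base-4 digit of the direction determines the corresponding digit of the position. So $L$ is uniformly sticky, and $\pi_\infty L=[0,1]$.

The set $L$ is a rotated four-corner Cantor set, as in Kahane's construction [9]. By Besicovitch's projection theorem, $\pi_tL$ is null for almost every $t$. The product $L^m$ therefore gives a set of measure zero in $\mathbb R^{m+1}$ to which Corollary 1.3 applies.

At $t=1/2$ the four digits project to only two values, so $\dim\pi_{1/2}L=1/2$. Thus the exceptional times in Theorem 1.4 cannot be dispensed with.

### 7.2. Sharpness of Theorem 1.10

Assume that $s-\alpha<d-k$, and put $r=\lceil\alpha\rceil-1$ and $e=\lfloor s-\alpha\rfloor+1$. Fix a subspace $U$ of dimension $r+e\le d-1$. The subspaces $W$ with $\dim\pi_WU=r$ form a non-empty submanifold of exactly the dimension stated in the theorem. We choose $F$ so that all of them are exceptional.

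If $s\le r+e$, take any $F\subseteq U$ of Assouad dimension $s$. Then $\dim_A\pi_WF\le r<\alpha$.

If $s>r+e$, then $s-r-e<\alpha-r\le1$. Take $F=U+F_0$, where $F_0$ lies in a line orthogonal to $U$ and has Assouad dimension $s-r-e$. Then $\dim_AF=s$. The image $\pi_WF$ is either an $r$-plane or linearly equivalent to $\mathbb R^r\times F_0$. In both cases its Assouad dimension is at most $s-e<\alpha$.
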